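\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\hc}{\mathbf{H}^2_{\mathbb{C}}}
\newcommand{\PU}{\mathbf{PU}(2,1)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Complex hyperbolic geometry of the Sierpi\'nski carpet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct convex cocompact subgroups of $\PU$ whose limit set is a Sierpi\'nski carpet. This answers a question of M.~Kapovich. The examples are complex hyperbolic triangle groups, such as $\Delta_{4,100,150;150}$. Each has a finite index subgroup isomorphic to the fundamental group of a compact hyperbolic 3-manifold with totally geodesic boundary.

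We also solve the discreteness problem beyond the critical point for the $(p,q,r)$-triangle groups with $4\le p\le 9$, $q$ large and $q\le r<\infty$, apart from the triples $(4,q,q)$: we list all the discrete groups in which $I_1I_3I_2I_3$ is elliptic, and give their presentations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A discrete group $\Gamma<\PU$ divides the sphere $S^3=\partial\hc$ into a limit set $\Lambda_\Gamma$ and a discontinuity region $\Omega_\Gamma$. The quotient of $\Omega_\Gamma$ carries a uniformizable spherical CR-structure. Two basic problems are to decide which groups are discrete, and to find the shapes that these two sets can take.

If $\Gamma$ is convex cocompact, then $\Lambda_\Gamma$ is its Gromov boundary. By Kapovich and Kleiner \cite{KK}, a connected one-dimensional Gromov boundary without local cut points is a Menger curve or a Sierpi\'nski carpet. Granier \cite{Granier} realized the Menger curve in $\PU$, and Ma and Xie \cite{MaXie} studied the 3-manifold at infinity of that example. Carpets are familiar limit sets in real hyperbolic 3-space. But that space is not a totally geodesic subspace of $\hc$, so the classical examples cannot be carried over.

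\begin{prob}[Kapovich {\cite[Section 10]{Kap}}]\label{prob}
Does some convex cocompact subgroup of $\PU$ have a Sierpi\'nski carpet as its limit set?
\end{prob}

We look for the answer among triangle groups. A \emph{$(p,q,r)$-triangle group} is generated by complex reflections $I_1,I_2,I_3$ of order two whose mirrors have no common point, where the mirrors of the pairs $(I_2,I_3)$, $(I_3,I_1)$, $(I_1,I_2)$ meet at the angles $\pi/p$, $\pi/q$, $\pi/r$. For $3\le p\le q\le r$ these groups form a one-parameter family. Put
$$W_A=I_1I_3I_2I_3,\qquad W_B=I_1I_2I_3 .$$
We write $\Delta_{p,q,r;n}$ for the member of the family in which the mirrors of $I_1$ and $I_3I_2I_3$ meet at the angle $\pi/n$, so that $W_A$ has order $n$.

The subject began with the ideal triangle groups of Goldman and Parker \cite{GP} and Schwartz \cite{S01}. Schwartz \cite{Sicm} conjectured that the discrete and faithful groups are those for which neither $W_A$ nor $W_B$ is elliptic; see \cite{PWX,JWX,Sbook} for results on this. For $p\le 9$ the family is of \emph{type $A$}: the word $W_A$ becomes elliptic first, at the \emph{critical point}. Schwartz expected a type $A$ family to contain a sequence of discrete unfaithful groups beyond that point. He analyzed $\Delta_{4,4,4;7}$ in \cite{S03}, Deraux \cite{Deraux} showed that $\Delta_{4,4,4;5}$ is a lattice, and Parker \cite{Parker} studied the equilateral groups. Recently Liao and Parker \cite{LP} proved non-discreteness, with two exceptions, for the type $B$ groups $\Delta_{p,q,r;n}$ with $p\le q\le r\le n$ in which $W_A$ and $W_B$ are both elliptic.

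Our starting point is the work of Ma, Xie and Xu \cite{MXX}. They showed that $\Delta_{4,\infty,\infty;\infty}$ uniformizes the complement of the chain link $8^4_1$. They also observed that $\Delta_{p,\infty,\infty;\infty}$ has hidden parabolic elements: the product of $I_1$ with each of the $p$ reflections of $\langle I_2,I_3\rangle$ is parabolic. Quijas-Aceves \cite{QA} has since uniformized chain link complements for $3\le p\le 9$. We deform these groups so that three of the $p$ parabolic classes become elliptic and the hidden ones become loxodromic. For suitable parities, the result is virtually a Kleinian group.

\subsection{Main results of the paper}
Write $S(m)=\sin^2(\pi/m)$.

\begin{thm}\label{thm:carpet}
Let $p\in\{4,6,8\}$, let $q\ge100$ be even, and let $r,n\ge2$ be integers with
$$S(r)+S(n)<S(q).$$
Then $\Gamma=\Delta_{p,q,r;n}$ is convex cocompact, and:
\begin{enumerate}[(i)]
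\item a finite index subgroup of $\Gamma$ is isomorphic to the fundamental group of a compact hyperbolic 3-manifold with non-empty totally geodesic boundary;
\item the limit set of $\Gamma$ is a Sierpi\'nski carpet;
\item this carpet lies in no topologically embedded 2-sphere in $S^3$.
\end{enumerate}
\end{thm}

One example is $\Delta_{4,100,150;150}$. So Problem \ref{prob} has a positive answer. This supplies the missing case of the following classification.

\begin{cor}\label{cor:limit}
Let $Z$ be a compact connected metrizable space with more than one point and without local cut points. Then $Z$ is homeomorphic to the limit set of a convex cocompact subgroup of $\PU$ if and only if $Z$ is the 3-sphere, the Menger curve or the Sierpi\'nski carpet.
\end{cor}

Our second theorem describes the part of a type $A$ family that lies beyond the critical point. Put $\kappa=1+2\cos(2\pi/p)$. Call an integer $n\ge2$ \emph{admissible} for $(p,q,r)$ if both of the following hold:
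\begin{enumerate}[(a)]
\item $S(n)<\kappa\,(S(q)-S(r))$, or $r=q$, or $(p,n)=(4,q)$;
\item $S(r)<\kappa\,(S(q)-S(n))$, or $n=q$.
\end{enumerate}

\begin{thm}\label{thm:class}
Let $4\le p\le9$ and $100\le q\le r<\infty$, with $(p,q,r)\ne(4,q,q)$.
\begin{enumerate}[(i)]
\item If $n$ is admissible, then $\Delta_{p,q,r;n}$ is convex cocompact, with the presentation \eqref{eq:pres} below.
\item There is an absolute constant $N$ such that, for $q\ge N$, every discrete $(p,q,r)$-triangle group with $W_A$ elliptic is $\Delta_{p,q,r;n}$ for an admissible $n$.
\end{enumerate}
\end{thm}

All large $n$ are admissible, so (i) confirms Schwartz's expectation for these triples. We do not compute the constant $N$.

Deforming a cusped group so that its parabolic elements become elliptic or loxodromic is the idea of Schwartz's horotube surgery \cite{Sbook}. We do not use his theorem, since we need explicit bounds and the isomorphism type of the deformed group. Instead we compare distances to the fixed points of the finite dihedral subgroups, and apply peak reduction in the manner of Whitehead \cite{Whitehead} and of Bestvina and Brady \cite{BB}. No fundamental domain has to be built. Vanishing sums of roots of unity, which enter the proof of (ii), were used for triangle groups by Parker \cite{Parker}.

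\medskip
\textbf{Outline of the paper}: Section \ref{sec:back} collects background material. Section \ref{sec:comb} proves a criterion for convex cocompactness and deduces Theorem \ref{thm:class}(i). Section \ref{sec:limit} proves Theorem \ref{thm:carpet} and Corollary \ref{cor:limit}. Section \ref{sec:nondisc} proves Theorem \ref{thm:class}(ii). Section \ref{sec:conj} lists what remains open.

\section{Background}\label{sec:back}

A general reference is Goldman's book \cite{Go}.

\subsection{The complex hyperbolic plane}
For $z,w\in\mathbb C^2$ write $z\cdot\bar w=z_1\bar w_1+z_2\bar w_2$. Give $\mathbb C^2\oplus\mathbb C$ the Hermitian form $\langle(z,t),(w,u)\rangle=z\cdot\bar w-t\bar u$. Then $\hc$ is the unit ball of $\mathbb C^2$, the point $z$ having the lift $(z,1)$. Let $o$ be the origin and $\overline{\hc}$ the closed ball.

A finitely generated group $\Gamma<\PU$ is \emph{convex cocompact} if an orbit map $\Gamma\to\hc$ is a quasi-isometric embedding. In that case $\Gamma$ is discrete and Gromov hyperbolic, and $\Lambda_\Gamma$ is equivariantly homeomorphic to its Gromov boundary.

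\subsection{Complex reflections}
A vector $\mathbf n$ with $\langle\mathbf n,\mathbf n\rangle=1$ is the \emph{polar vector} of the complex reflection $\mathbf z\mapsto\mathbf z-2\langle\mathbf z,\mathbf n\rangle\mathbf n$. Two distinct mirrors meet in $\hc$ exactly when their polar vectors satisfy $|\langle\mathbf n,\mathbf n'\rangle|=\cos\theta$ with $0<\theta\le\pi/2$. Then $\theta$ is the angle between them.

Move the intersection point to the origin. In a suitable unitary basis, the two reflections are then the complexifications of two reflections of $\mathbb R^2$ whose axes make the angle $\theta$. Their product has eigenvalues $e^{\pm2i\theta}$. In particular, every non-trivial power of the product has exactly one fixed point in $\overline{\hc}$.

\subsection{Dirichlet half-spaces}
For $y\in\hc$ and $x\in\overline{\hc}$ put
$$\lambda(y)=\sqrt{1-|y|^2},\qquad h_x(y)=\frac{|1-x\cdot\bar y|}{\lambda(y)} .$$
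The ratio $h_x(y)/h_x(y')$ is a positive continuous function of $x\in\overline{\hc}$. It is unchanged when one isometry is applied to $x,y,y'$. Also $h_x(o)=1$ and $h_o(y)=\cosh(d(o,y)/2)$. The \emph{Dirichlet half-space} of $y$ is
$$H(y)=\{x\in\overline{\hc}:h_x(y)\le1\}.$$
The function $|1-z\cdot\bar w|^{1/2}$ satisfies the triangle inequality on the closed ball \cite[Proposition 5.1.2]{Rudin}. Therefore
\begin{equation}\label{eq:rudin}
H(y)\cap H(y')\neq\emptyset\quad\Longrightarrow\quad|1-y\cdot\bar y'|^{1/2}\le\lambda(y)^{1/2}+\lambda(y')^{1/2}.
\end{equation}

\subsection{Peak reduction}
The next lemma does not assume that the height function is proper. This is why it can be used before discreteness is known.

\begin{lem}\label{lem:peak}
Let $K$ be a countable connected graph, $F\ge0$ a function on its vertices, and $\eta>0$. Assume:
\begin{enumerate}[(i)]
\item for every vertex $y$, any two neighbours of $y$ with $F\le F(y)+\eta$ are joined by a path whose interior vertices have $F<F(y)-\eta$;
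\item there is a vertex $y_0$ all of whose neighbours have $F>F(y_0)+\eta$.
\end{enumerate}
Then $d_K(y,y_0)\le3F(y)/\eta$ for every vertex $y$.
\end{lem}

\begin{proof}
Since $F\ge0$, it suffices to show that each vertex $y_1\ne y_0$ has a neighbour with $F<F(y_1)-\eta/3$. Suppose that some $y_1\neq y_0$ has none. Put
$$F'(y)=\lfloor3F(y)/\eta\rfloor\quad(y\ne y_1),\qquad F'(y_1)=\lfloor3F(y_1)/\eta\rfloor-2 .$$
Order the vertices first by $F'$ and then by a fixed enumeration. This is a well-order $\prec$. Since $3F/\eta-3<F'\le3F/\eta$, we have
$$F(y')<F(y)-\eta\ \Longrightarrow\ y'\prec y\ \Longrightarrow\ F(y')\le F(y)+\eta .$$
Each of $y_0$ and $y_1$ precedes all of its neighbours.

Among the simple paths from $y_0$ to $y_1$, choose one whose greatest vertex $y$ is as small as possible. Then $y$ is not an endpoint. By (i), its two neighbours on the path are joined through vertices preceding $y$. This gives a path with a smaller greatest vertex, a contradiction.
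\end{proof}

\section{Combinatorics of the Dirichlet half-spaces of $\Delta_{p,q,r;n}$}\label{sec:comb}

From now on $4\le p\le9$ and $\zeta=e^{2\pi i/p}$. Thus $1\le\kappa<3$, and $\kappa=1$ only for $p=4$. The main result of this section is Theorem \ref{thm:crit}.

\subsection{The matrix representation}
For $j\in\mathbb Z/p$ let
$$s_j(z_1,z_2)=(\zeta^jz_2,\zeta^{-j}z_1),\qquad R(z_1,z_2)=(\zeta z_1,\zeta^{-1}z_2).$$
The $s_j$ and the powers of $R$ form a dihedral group $G$ of order $2p$, whose only fixed point is $o$. The polar vector of $s_j$ is $\mathbf e_j=(1,-\zeta^{-j},0)/\sqrt2$. After conjugation we may take
$$I_3=s_0,\qquad I_2=s_1,\qquad I_3I_2I_3=s_{-1}.$$
Write $I=I_1$, with polar vector $\mathbf n=(v,b)$, where $v\in\mathbb C^2$, $b>0$ and $|v|^2=1+b^2$. The scalar unitary matrices and the map $(z_1,z_2)\mapsto(\bar z_2,\bar z_1)$ commute with $G$. So we may assume that $v_1$ is real and $v_1\ge|v_2|$.

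Put $A=|v|^2/2$ and $B=v_1\bar v_2$. The position of the mirror of $I$ is recorded by the numbers
\begin{equation}\label{eq:eps}
\eps_j=1-|\langle\mathbf n,\mathbf e_j\rangle|^2=1-A+\re(B\zeta^{-j}).
\end{equation}
If $\eps_j>0$, the mirrors of $I$ and $s_j$ meet at an angle $\theta_j$ with $\sin^2\theta_j=\eps_j$. For $\Delta_{p,q,r;n}$ we have
$$\eps_0=S(q),\qquad\eps_1=S(r),\qquad\eps_{-1}=S(n).$$
Formula \eqref{eq:eps} gives
\begin{equation}\label{eq:rec}
\eps_2-\eps_{-1}=\kappa(\eps_1-\eps_0),\qquad\eps_{-2}-\eps_1=\kappa(\eps_{-1}-\eps_0).
\end{equation}
So the inequalities in (a) and (b) say that $\eps_2<0$ and $\eps_{-2}<0$, respectively.

The chain link group $\Delta_{p,\infty,\infty;\infty}$ is the case where all $\eps_j$ vanish. There $b=1$ and $v=v^0=(\sqrt2,0)$.

\begin{lem}\label{lem:par}
Any $\eps_{-1},\eps_0,\eps_1\in[0,10^{-3}]$ determine a unique pair $(v,b)$, normalized as above. It depends continuously on them, and
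$$|b^2-1|\le0.011,\qquad|v_2|\le0.0032,\qquad|v-v^0|\le0.006 .$$
\end{lem}

\begin{proof}
With $\phi=2\pi/p$, the equations \eqref{eq:eps} for $j=-1,0,1$ are equivalent to
$$\re B=\frac{2\eps_0-\eps_1-\eps_{-1}}{2(1-\cos\phi)},\qquad\im B=\frac{\eps_1-\eps_{-1}}{2\sin\phi},\qquad A=1-\eps_0+\re B .$$
Here $1-\cos\phi>0.233$ and $\sin\phi>0.64$. Hence $|\re B|\le0.0043$, $|B|\le0.0044$ and $|A-1|\le0.0053$. Then $b^2=2A-1$, $v_1^2=A+\sqrt{A^2-|B|^2}\in[1.989,2.011]$, and $v_2=\bar B/v_1$. The bounds follow.
\end{proof}

\begin{thm}\label{thm:crit}
Let $J\subset\mathbb Z/p$ contain $-1,0,1$. Suppose that $\eps_j=S(m_j)$ with an integer $m_j\ge100$ for $j\in J$, and that $\eps_j<0$ for $j\notin J$. Then $\langle I_1,I_2,I_3\rangle$ is convex cocompact, and it has the presentation
\begin{equation}\label{eq:pres}
\big\langle I_1,I_2,I_3\ \big|\ I_1^2,\ I_2^2,\ I_3^2,\ (I_2I_3)^p,\ (I_1s_j)^{m_j}\ (j\in J)\big\rangle,
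\end{equation}
where $s_j=(I_2I_3)^jI_3$.
\end{thm}

We keep these hypotheses until the theorem is proved. Since $S(100)<10^{-3}$, Lemma \ref{lem:par} applies.

Let $\widehat\Gamma$ be the abstract group \eqref{eq:pres}, and $\rho:\widehat\Gamma\to\PU$ the natural homomorphism. It is injective on the dihedral subgroups $G$ and $D_j=\langle I,s_j\rangle$, $j\in J$. Let $f_j\in\hc$ be the fixed point of $\rho(D_j)$.

Define a graph $K$ whose vertices are the left cosets of $G$ and of the $D_j$. For each $\gamma\in\widehat\Gamma$, join $\gamma G$ to $\gamma IG$ and to every $\gamma D_j$. This graph is connected and locally finite. The group $\widehat\Gamma$ acts on it with finite stabilizers and finite quotient.

The vertices $\gamma G$ and $\gamma D_j$ have \emph{positions} $\rho(\gamma)o$ and $\rho(\gamma)f_j$. We denote these vertices by $\gamma o$ and $\gamma f_j$, and evaluate $h_x$, $\lambda$ and $H$ at their positions. We do not assume that distinct vertices have distinct positions.

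\subsection{The neighbours of $o$}
These are the vertices $gIo$ with $g\in G$, and $R^af_j$ with $a\in\mathbb Z/p$ and $j\in J$. The vertex $R^af_j$ is adjacent to $R^aIo$ and to $R^as_jIo$.

Put $u_j=(v+s_jv)/2$. This is the orthogonal projection of $v$ to the line fixed by $s_j$, so $|u_j|^2=b^2+\eps_j$. Direct computation gives
\begin{equation}\label{eq:pos}
Io=\frac{2b\,v}{1+2b^2},\quad\lambda(Io)=\frac1{1+2b^2},\qquad f_j=\frac{b\,u_j}{|u_j|^2},\quad\lambda(f_j)=\frac{\sqrt{\eps_j}}{|u_j|},
\end{equation}
and
\begin{equation}\label{eq:HI}
H(Io)=\{x\in\overline{\hc}:|1+2b^2-2b\,x\cdot\bar v|\le1\}.
\end{equation}

\begin{prop}\label{prop:I}
For the half-spaces $H(gIo)$:
\begin{enumerate}[(i)]
\item $H(Io)\cap H(R^aIo)=\emptyset$ if $a\not\equiv0 \pmod p$.
\item $H(Io)\cap H(s_jIo)=\emptyset$ if $j\notin J$.
\item If $j\in J$ and $x\in H(Io)\cap H(s_jIo)$, then $h_x(f_j)<1$.
\end{enumerate}
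\end{prop}

\begin{proof}
For (i), let $x\in H(Io)$. By \eqref{eq:HI}, $|1+2b^2-2bv_1x_1|\le1+2b|v_2|$. By Lemma \ref{lem:par},
$$\frac{1+2b|v_2|}{1+2b^2}\le\frac{1.0065}{2.978}<0.34<\sin\frac\pi9\le\sin\frac\pi p .$$
So $x_1\ne0$ and $|\arg x_1|<\pi/p$. Since $R^a$ multiplies $x_1$ by $\zeta^a$, (i) follows.

For (ii) and (iii), \eqref{eq:HI} shows that $\re(x\cdot\bar v)\ge b$ on $H(Io)$, with equality only if $x\cdot\bar v=b$. The same holds on $H(s_jIo)$ with $s_jv$ in place of $v$. So a common point $x$ satisfies
$$\re(x\cdot\bar u_j)\ge b,\quad\text{with equality only if }x\cdot\bar u_j=b .$$
If $j\notin J$, then $|u_j|<b$ and there is no such point.

If $j\in J$, put $c=b/|u_j|<1$ and $w=x\cdot\bar u_j/|u_j|$. Then $|w|\le1$, and either $\re w>c$ or $w=c$. In both cases
$$|1-cw|^2-(1-c^2)=c\big(c(1+|w|^2)-2\re w\big)<0 .$$
By \eqref{eq:pos}, this says that $h_x(f_j)<1$.
\end{proof}

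\begin{prop}\label{prop:f}
For $j\in J$, the half-space $H(R^af_j)$ is disjoint from the half-spaces of all the other neighbours of $o$, except possibly $R^aIo$ and $R^as_jIo$.
\end{prop}

\begin{proof}
By \eqref{eq:pos} and Lemma \ref{lem:par},
$$0.330\le\lambda(Io)\le0.336,\qquad\lambda(f_j)\le0.032 .$$
We compare the neighbours of $o$ with their positions for $(v,b)=(v^0,1)$, which are
$$R^aIo:\ \tfrac{2\sqrt2}3(\zeta^a,0),\qquad s_jIo:\ \tfrac{2\sqrt2}3(0,\zeta^{-j}),\qquad R^af_j:\ \tfrac1{\sqrt2}(\zeta^a,\zeta^{-j-a}).$$
The norm of each neighbour differs from that of its model by less than $0.001$. The vectors $v$ and $u_j$ are within $0.006$ of their models, which have norm at least $1$. So the corresponding unit vectors differ by at most $0.012$. Hence each neighbour is within $0.013$ of its model, and each number $|1-y\cdot\bar y'|$ is within $0.026$ of its model value.

Let $y=R^af_j$, and let $y'=gIo$ be different from $R^aIo$ and $R^as_jIo$. The model value is $|1-\frac23\zeta^k|$ with $k\not\equiv0$, which exceeds $0.65$. Thus
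$$|1-y\cdot\bar y'|^{1/2}>0.78>\sqrt{0.032}+\sqrt{0.336}.$$

Now let $y'=R^{a'}f_{j'}$ with $(a',j')\ne(a,j)$. The model value is $|1-(\zeta^k+\zeta^l)/2|$ with $(k,l)\not\equiv(0,0)$. It is at least $\min\{\sin(\pi/9),\,1-\cos(2\pi/9)\}>0.233$. Thus
$$|1-y\cdot\bar y'|^{1/2}>0.45>2\sqrt{0.032}.$$
In both cases \eqref{eq:rudin} gives the result.
\end{proof}

\subsection{The neighbours of $f_j$}
Let $j\in J$ and $m=m_j$. The neighbours of $f_j$ are the vertices $y_k=(Is_j)^ko$, $k\in\mathbb Z/m$. Consecutive ones are adjacent in $K$, so they form a polygon.

\begin{prop}\label{prop:polygon}
Let $x\in\overline{\hc}$. Any two vertices of this polygon with $h_x\le h_x(f_j)$ are joined by an arc of the polygon whose interior vertices have $h_x<h_x(f_j)$.
\end{prop}

\begin{proof}
Move $f_j$ to the origin, and choose unitary coordinates in which $D_j$ is real and $s_j$ fixes the first axis. The point $y_0$ lies on the mirror of $s_j$. After multiplying the coordinates by a unit scalar, we have
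$$y_k=c\,\big(\cos(2\pi k/m),\ \sin(2\pi k/m)\big),\qquad0<c<1 .$$
Put $w(t)=x_1\cos t+x_2\sin t$ and
$$\Phi=|1-cw|^2-(1-c^2)=c^2(1+|w|^2)-2c\re w .$$
Then $h_x(y_k)-h_x(f_j)$ has the sign of $\Phi(2\pi k/m)$. Since $w''=-w$ and $|w|\le1$,
$$\Phi''+\Phi=c^2\big(1-|w|^2+2|w'|^2\big)\ge0 .$$
The right side vanishes on no interval, because $w'=0$ on an interval forces $w=0$ there.

Suppose that $\Phi\le0$ at two distinct angles. Then $\re w>0$ at both, so they are not antipodal. Write them as $\alpha<\beta<\alpha+\pi$. The function $\sigma(t)=\cos(t-\frac{\alpha+\beta}2)$ is positive on $[\alpha,\beta]$, and
$$\big(\sigma^2(\Phi/\sigma)'\big)'=\sigma\,(\Phi''+\Phi).$$
So $\sigma^2(\Phi/\sigma)'$ is strictly increasing, and $\Phi/\sigma$ has no interior maximum. Therefore $\Phi<0$ on $(\alpha,\beta)$.
\end{proof}

\subsection{Convex cocompactness}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
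Let $y$ be $o$ or one of the $f_j$, and let $x\in\overline{\hc}$. Any two neighbours of $y$ with $h_x\le h_x(y)$ are joined by a path whose interior vertices are neighbours of $y$ with $h_x<h_x(y)$. For $y=f_j$ this is Proposition \ref{prop:polygon}. For $y=o$, Propositions \ref{prop:I} and \ref{prop:f} and the $G$-symmetry leave three possibilities. The two neighbours are equal, or they are adjacent, or they are $gIo$ and $gs_jIo$ and are joined through $gf_j$.

This property is stable. There is $\eta>0$ such that, for all these $y$ and $x$, any two neighbours with $h_x\le e^{\eta}h_x(y)$ are joined by a path whose interior vertices have $h_x<e^{-\eta}h_x(y)$. Otherwise there would be failures for sequences $\eta_i\to0$ and $x_i\to x$, with a fixed vertex $y$ and a fixed pair of neighbours. The path given by the previous paragraph for $x$ would then work for $x_i$ when $i$ is large. Decrease $\eta$ so that $h_o>e^\eta$ at all the neighbours of $o$.

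Put $F=\log h_o$ on the vertices of $K$. Hypothesis (i) of Lemma \ref{lem:peak} at the vertex $\gamma y$ is the stable property at $y$ for $x=\rho(\gamma)^{-1}o$. Hypothesis (ii) holds for the vertex $o$. Hence
$$d_K(o,\gamma o)\le\frac3\eta\log\cosh\frac{d(o,\rho(\gamma)o)}2\le\frac3{2\eta}\,d(o,\rho(\gamma)o)\qquad(\gamma\in\widehat\Gamma).$$
So the kernel of $\rho$ lies in $G$, and is therefore trivial. Since $K$ is quasi-isometric to $\widehat\Gamma$, the orbit map is a quasi-isometric embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}(i)]
Condition (b) gives $n\ge q\ge100$, so the group exists by Lemma \ref{lem:par}. Regard \eqref{eq:eps} as a function of $j\in\mathbb R/p\mathbb Z$. It is a constant plus a sinusoid, so the set where it is non-negative is connected. By \eqref{eq:rec}, admissibility leaves the following cases.
\begin{itemize}[-]
\item $\eps_2<0$ and $\eps_{-2}<0$. Then $J=\{-1,0,1\}$.
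\item $r=q$ and $\eps_{-2}<0$. Then $\eps_{1-j}=\eps_j$, so $J=\{-1,0,1,2\}$ and $m_2=n$.
\item $n=q$ and $\eps_2<0$. Then $\eps_{-1-j}=\eps_j$, so $J=\{-2,-1,0,1\}$ and $m_{-2}=r$.
\item $n=q=r$. Then $B=0$, $J=\mathbb Z/p$, and all $m_j=q$.
\item $p=4$ and $n=q$. Then $J=\mathbb Z/4$ and $m_2=r$.
\end{itemize}
In each case $(m_{-1},m_0,m_1)=(n,q,r)$ and $\eps_j<0$ outside $J$. So Theorem \ref{thm:crit} applies.
\end{proof}

\section{Topology of the limit set of $\Delta_{p,q,r;n}$}\label{sec:limit}

In this section $p,q,r,n$ are as in Theorem \ref{thm:carpet}. Then $r,n>q$, and since $\kappa\ge1$, \eqref{eq:rec} gives
$$\eps_{\pm2}\le S(r)+S(n)-S(q)<0 .$$
As in the first case above, Theorem \ref{thm:crit} applies with $J=\{-1,0,1\}$. So $\Gamma=\Delta_{p,q,r;n}$ is convex cocompact and
\begin{equation}\label{eq:pres4}
\Gamma=\big\langle I_1,I_2,I_3\ \big|\ I_i^2,\ (I_2I_3)^p,\ (I_3I_1)^q,\ (I_1I_2)^r,\ (I_1I_3I_2I_3)^n\big\rangle .
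\end{equation}

\subsection{A truncated tetrahedron}
Let $W$ be the Coxeter group with generators $\alpha,\beta,\alpha',\beta'$ and exponents
$$m_{\alpha\alpha'}=q/2,\quad m_{\beta\beta'}=p/2,\quad m_{\alpha\beta}=m_{\alpha'\beta'}=r,\quad m_{\alpha\beta'}=m_{\alpha'\beta}=n .$$
Exchanging primed and unprimed letters defines an involution $\tau$ of $W$. Eliminate $\alpha'=\tau\alpha\tau$ and $\beta'=\tau\beta\tau$ from the presentation of $W\rtimes\langle\tau\rangle$. The result is \eqref{eq:pres4}, with $(I_1,I_2,I_3)=(\alpha,\beta,\tau)$. Hence $W$ is a subgroup of index two in $\Gamma$.

\begin{prop}\label{prop:tet}
The group $W$ acts faithfully, properly and cocompactly by isometries on a convex subset $C\subset\mathbf H^3_{\mathbb R}$ with non-empty interior, whose boundary is a non-empty union of disjoint planes.
\end{prop}

\begin{proof}
On the two eigenspaces of $\tau$, the Gram matrix $(-\cos(\pi/m_{st}))$ of $W$ becomes
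$$\begin{pmatrix}1\mp\cos\frac{2\pi}q&-(\cos\frac\pi r\pm\cos\frac\pi n)\\[2pt]-(\cos\frac\pi r\pm\cos\frac\pi n)&1\mp\cos\frac{2\pi}p\end{pmatrix}.$$
With the upper signs, the diagonal entries lie in $(0,1]$ and the other entries are less than $-1$. So this block has signature $(1,1)$. With the lower signs the block is positive definite. The total signature is $(3,1)$, so the Gram matrix is that of a polyhedron with four faces in $\mathbf H^3_{\mathbb R}$ \cite{Vinberg}. The reflections in these faces generate a discrete group isomorphic to $W$.

Any three faces have dihedral angles $(2\pi/p,\pi/r,\pi/n)$ or $(2\pi/q,\pi/r,\pi/n)$, with sum less than $\pi$. So they have a common perpendicular plane. Cutting along these four planes gives a compact truncated tetrahedron $T$; see \cite{Fujii}.

Let $C$ be the union of the $W$-translates of $T$. Each triangular face of $T$ is perpendicular to the adjacent mirrors. So the translates of these faces fit together into disjoint planes, which form the boundary of the convex set $C$.
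\end{proof}

\subsection{The carpet}

\begin{proof}[Proof of Theorem \ref{thm:carpet}]
By Selberg's lemma, $W$ has a torsion-free subgroup $W_0$ of finite index. Then $C/W_0$ is a compact hyperbolic 3-manifold with non-empty totally geodesic boundary. This proves (i).

By cocompactness, the boundary planes of $C$ are a definite distance apart and form a locally finite family. The limit set of $W$ in $\partial\mathbf H^3_{\mathbb R}$ is thus the complement of a family of open round disks with disjoint closures and with diameters tending to zero. It is nowhere dense, because it is not the whole sphere. By Whyburn's theorem \cite{Whyburn}, it is a Sierpi\'nski carpet. Both this set and $\Lambda_\Gamma$ are $W$-equivariantly homeomorphic to the Gromov boundary of $W$. This proves (ii).

For (iii), take the truncating planes of the triples $\{\alpha,\beta,\alpha'\}$ and $\{\alpha,\beta,\beta'\}$. Both are invariant under $\alpha\beta$. Their circles at infinity correspond to disjoint simple closed curves $c,c'\subset\Lambda_\Gamma$, each invariant under $I_1I_2$.

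The cyclic group $\langle I_1I_2\rangle$ of order $r$ acts freely on $S^3$, with a lens space as quotient. The images of $c$ and $c'$ have connected preimages, so each generates the first homology group $\mathbb Z/r$ of the lens space. The linking pairing on this group is non-degenerate. Hence the two images have rational linking number $k/r$ with $k$ prime to $r$, and $c$ and $c'$ have linking number $k\neq0$.

If $c$ and $c'$ lay on an embedded 2-sphere, one of them would bound a disk missing the other. Their linking number would then be zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
The three spaces occur for cocompact lattices, for Granier's group \cite{Granier}, and for the groups of Theorem \ref{thm:carpet}.

Conversely, let $\Gamma'$ be convex cocompact with limit set $Z$, and not a cocompact lattice. We may assume that it is torsion-free. Then $(\hc\cup\Omega_{\Gamma'})/\Gamma'$ is a compact complex surface with non-empty strictly pseudoconvex boundary, and it contains no rational curve. By Bogomolov and de Oliveira \cite{BO}, such a surface is diffeomorphic to a Stein domain. So it has the homotopy type of a 2-complex, and $\Gamma'$ has cohomological dimension at most two.

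By Bestvina and Mess \cite{BM}, the dimension of $Z$ is one less than the cohomological dimension of $\Gamma'$. So $Z$ is one-dimensional, and the theorem of Kapovich and Kleiner \cite{KK} quoted in the introduction applies.
\end{proof}

\section{Non-discreteness of the remaining groups}\label{sec:nondisc}

In this section we prove Theorem \ref{thm:class}(ii). Let $\Gamma$ be a discrete $(p,q,r)$-triangle group with $W_A$ elliptic, where $(p,q,r)$ is as in that theorem and $q$ is large. Thus $\eps_{-1}>0$.

Whenever $\eps_j\ge0$, write $\eps_j=\sin^2\theta_j$ with $0\le\theta_j\le\pi/2$, and put
$$\omega_j=e^{2i\theta_j},\qquad c_j=\omega_j+\bar\omega_j=2-4\eps_j .$$
Elliptic elements of a discrete group have finite order, so $\omega_j$ is a root of unity.

\subsection{The hidden elliptic elements}
We use Mann's theorem \cite{Mann}. Suppose that a rational linear combination of $k$ roots of unity vanishes, and that no proper non-empty subsum does. Then the ratio of any two of these roots has order dividing the product of the primes up to $k$.

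Call two roots of unity \emph{equivalent} if their ratio has order dividing $30030\,p$. Write the relations \eqref{eq:rec} in terms of the $c_j$, and expand $\kappa=1+\zeta+\bar\zeta$. Each relation becomes a vanishing sum of sixteen terms. By Mann's theorem, it holds separately in each equivalence class. Two roots of unity close enough to $1$ are equivalent only if they are equal.

\begin{prop}\label{prop:hidden}
If $q$ is large enough, then:
\begin{enumerate}[(i)]
\item $\eps_2<0$, or $r=q$, or $p=4$ and $\theta_{-1}=\pi/q$;
\item $\eps_{-2}<0$, or $\theta_{-1}=\pi/q$.
\end{enumerate}
In particular, $\theta_{-1}\le\pi/q$.
\end{prop}

\begin{proof}
For (i), suppose that $\eps_2\ge0$ and $q<r$. We have
$$c_2-c_{-1}=\kappa(c_1-c_0).$$
The four roots $\omega_0^{\pm1},\omega_1^{\pm1}$ lie in distinct classes. Each must be matched by one of the four terms on the left, hence by exactly one. So $\kappa=1$ and $p=4$, and either $\omega_{-1}^{\pm1}=\omega_0$ or $\omega_2^{\pm1}=-\omega_0$.

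In the first case $\theta_{-1}=\pi/q$. In the second case $\eps_0+\eps_2=1$. Since $\zeta^2=-1$, \eqref{eq:eps} then gives $A=1/2$. This means that $b=0$, which is excluded.

For (ii), suppose that $\eps_{-2}\ge0$. We have
\begin{equation}\label{eq:second}
c_{-2}+\kappa c_0=c_1+\kappa c_{-1}.
\end{equation}
First let $q<r$. By (i) we may assume that $\eps_2<0$. Then \eqref{eq:rec} gives $\eps_{-1}<3\eps_0$ and $\eps_{-2}<10\eps_0$. So all the roots in \eqref{eq:second} are close to $1$, and equivalent ones are equal. The root $\omega_0$ occurs on the left with a positive coefficient, so it occurs on the right. Since $q\ne r$, this forces $\theta_{-1}=\pi/q$.

Now let $q=r$, so that $p\ge5$ and $\kappa>1$. The class of $\omega_0$ does not contain $\bar\omega_0$, so it contains at most one root from each conjugate pair. In this class, \eqref{eq:second} reads
$$\delta\,\omega_{-2}^{\pm1}+(\kappa-1)\,\omega_0=\delta'\kappa\,\omega_{-1}^{\pm1},\qquad\delta,\delta'\in\{0,1\}.$$
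If $\delta'=1$, equality holds in the triangle inequality, and $\theta_{-1}=\pi/q$. If $\delta'=0$, then $\kappa=2$, $p=6$ and $\omega_{-2}^{\pm1}=-\omega_0=-\omega_1$. So $\eps_{-2}+\eps_1=1$. Since $\zeta^3=-1$, this again gives $b=0$.

Finally, $\eps_{-2}<0$ implies $\eps_{-1}<\eps_0$ by \eqref{eq:rec}. This gives the last assertion.
\end{proof}

\subsection{The rotation angle of $W_A$}

\begin{prop}\label{prop:primitive}
If $q$ is large enough, then $\theta_{-1}=\pi/n$ for an integer $n$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of such discrete groups, with $p$ fixed and $q\to\infty$, in which $\theta=\theta_{-1}=k\pi/n$ with $k\ge2$ and $\gcd(k,n)=1$. By Proposition \ref{prop:hidden} and Lemma \ref{lem:par}, $\theta\to0$ and $\mathbf n\to\mathbf n^0=(\sqrt2,0,1)$.

Let $\mathbf e$ be the unit multiple of $\mathbf e_{-1}$ with $\langle\mathbf n,\mathbf e\rangle=\cos\theta$. Then $\mathbf e\to\mathbf e_{-1}$. For each integer $l$, the dihedral group $\langle I,s_{-1}\rangle$ contains the reflection $I'$ with polar vector
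$$\mathbf n'=\frac{\sin(\theta-l\pi/n)\,\mathbf e+\sin(l\pi/n)\,\mathbf n}{\sin\theta}.$$
After passing to a subsequence, either $k$ is constant or $k\to\infty$. Take $l=1$ in the first case and $l=\lfloor k/2\rfloor$ in the second. Then $\mathbf n'$ tends to $\mathbf n'_\infty=(1-t)\mathbf e_{-1}+t\,\mathbf n^0$, where $1/t$ is an integer and $t\le1/2$.

Let $g$ be the limit of $I's_0$. We compute
$$|\langle\mathbf n'_\infty,\mathbf e_0\rangle|^2=1-(1-t^2)\sin^2(\pi/p)<1,$$
so $g$ is elliptic. If $g$ had finite order, four times this number would be an algebraic integer. Then $4t^2\sin^2(\pi/p)$ would be a non-zero algebraic integer. This is impossible, since all its conjugates have absolute value less than $1$. So $g$ has infinite order.

The fixed point $x$ of $g$ is not $o$, because the last coordinate of $\mathb{n}'_\infty$ is $t\ne0$. Choose $h\in G$ with $hx\ne x$. Choose $a\ge1$ such that $g^a$ is so close to the identity that $g^a$ and $hg^ah^{-1}$ move $x$ by less than the Margulis constant.

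Far along the sequence, $u=(I's_0)^a$ and $huh^{-1}$ also move $x$ by less than that constant. Moreover, $u^2$ and $hu^2h^{-1}$ each have a single fixed point in $\overline{\hc}$, and these are distinct points of $\hc$. By the Margulis lemma, $u$ and $huh^{-1}$ generate a virtually nilpotent discrete group. Such a group fixes a point of $\hc$, or preserves a set of one or two boundary points. Either way $u^2$ and $hu^2h^{-1}$ have a common fixed point, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}(ii)]
By Proposition \ref{prop:primitive}, $\Gamma=\Delta_{p,q,r;n}$ for an integer $n$. By \eqref{eq:rec}, the two assertions of Proposition \ref{prop:hidden} are conditions (a) and (b).
\end{proof}

\section{A conjectural picture on the limit sets}\label{sec:conj}

The converse in Theorem \ref{thm:class} is proved only for large $q$, and not for the triples $(4,q,q)$. Those triples behave differently. There $\eps_2=\eps_{-1}$, and Theorem \ref{thm:crit} shows that $\Delta_{4,q,q;n}$ is convex cocompact whenever $q,n\ge100$.

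We have identified the limit set only under the hypotheses of Theorem \ref{thm:carpet}. When $J=\{-1,0,1\}$, the neighbours of $o$ in $K$ form a subdivided Cayley graph of $G$. It is a prism for even $p$, and a non-planar M\"obius ladder for odd $p$. This suggests the following.

\begin{conj}
The limit set of a group in Theorem \ref{thm:crit} is a Sierpi\'nski carpet if $J=\{-1,0,1\}$ and both $p$ and $q$ are even. In all other cases it is a Menger curve.
\end{conj}

The first sentence follows from the argument of Section \ref{sec:limit}; the second is open. Theorem \ref{thm:carpet}(iii) also leaves open whether a carpet limit set in $\partial\hc$ can ever lie in an embedded 2-sphere.

\begin{thebibliography}{99}

\bibitem{BB} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem{BM} M. Bestvina and G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

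\bibitem{BO} F. Bogomolov and B. de Oliveira, \emph{Stein small deformations of strictly pseudoconvex surfaces}, Contemp. Math. 207 (1997).

\bibitem{Deraux} M. Deraux, \emph{Deforming the $\mathbb R$-Fuchsian $(4,4,4)$-triangle group into a lattice}, Topology 45 (2006).

\bibitem{Fujii} M. Fujii, \emph{Hyperbolic 3-manifolds with totally geodesic boundary which are decomposed into hyperbolic truncated tetrahedra}, Tokyo J. Math. 13 (1990).

\bibitem{Go} W. Goldman, \emph{Complex hyperbolic geometry}, Oxford University Press, 1999.

\bibitem{GP} W. Goldman and J. Parker, \emph{Complex hyperbolic ideal triangle groups}, J. Reine Angew. Math. 425 (1992).

\bibitem{Granier} J. Granier, \emph{Groupes discrets en g\'eom\'etrie hyperbolique: aspects effectifs}, thesis, Universit\'e de Fribourg, 2015.

\bibitem{JWX} Y. Jiang, J. Wang and B. Xie, \emph{A uniformizable spherical CR structure on a two-cusped hyperbolic 3-manifold}, arXiv:2101.09861.

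\bibitem{Kap} M. Kapovich, \emph{Lectures on complex hyperbolic Kleinian groups}, arXiv:1911.12806.

\bibitem{KK} M. Kapovich and B. Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem{LP} W. Liao and J. Parker, \emph{Non-discrete complex hyperbolic $(p_1,p_2,p_3;p_4)$-triangle groups}, arXiv:2610.35197.

\bibitem{MaXie} J. Ma and B. Xie, \emph{Menger curve and spherical CR uniformization of a closed hyperbolic 3-manifold}, arXiv preprint.

\bibitem{MXX} J. Ma, B. Xie and M. Xu, \emph{Complex hyperbolic geometry of chain links}, arXiv:2403.01531.

\bibitem{Mann} H. Mann, \emph{On linear relations between roots of unity}, Mathematika 12 (1965).

\bibitem{Parker} J. Parker, \emph{Unfaithful complex hyperbolic triangle groups I: Involutions}, Pacific J. Math. 238 (2008).

\bibitem{PWX} J. Parker, J. Wang and B. Xie, \emph{Complex hyperbolic $(3,3,n)$ triangle groups}, Pacific J. Math. 280 (2016).

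\bibitem{QA} J. Quijas-Aceves, \emph{Spherical CR uniformization for 7 links}, arXiv:2611.30797.

\bibitem{Rudin} W. Rudin, \emph{Function theory in the unit ball of $\mathbb C^n$}, Springer, 1980.

\bibitem{S01} R. Schwartz, \emph{Ideal triangle groups, dented tori, and numerical analysis}, Ann. of Math. 153 (2001).

\bibitem{Sicm} R. Schwartz, \emph{Complex hyperbolic triangle groups}, Proc. ICM (Beijing, 2002), Vol. II.

\bibitem{S03} R. Schwartz, \emph{Real hyperbolic on the outside, complex hyperbolic on the inside}, Invent. Math. 151 (2003).

\bibitem{Sbook} R. Schwartz, \emph{Spherical CR geometry and Dehn surgery}, Ann. of Math. Studies 165, 2007.

\bibitem{Vinberg} E. Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys 40 (1985).

\bibitem{Whitehead} J. H. C. Whitehead, \emph{On equivalent sets of elements in a free group}, Ann. of Math. 37 (1936).

\bibitem{Whyburn} G. Whyburn, \emph{Topological characterization of the Sierpi\'nski curve}, Fund. Math. 45 (1958).

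\end{thebibliography}

\end{document}
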